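# Meso scale construction of Cantor sets with prescribed harmonic measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge1$ and every $s\in(n-1,n)$ we construct an Ahlfors $s$-regular Cantor set in $\mathbb R^{n+1}$ whose harmonic measure with pole at infinity is equal to the normalized Hausdorff measure. Hence Ahlfors regularity does not force a dimension drop at any codimension between one and two. The construction reverses the meso scale algebraic system for a cloud of small conductors: the charges are prescribed, and the geometry is the unknown.

The same system shows that every $s$-regular probability measure on a uniformly disconnected compact metric space becomes a harmonic measure after a suitable bi-Lipschitz embedding into $\mathbb R^{n+1}$. All these sets can be placed in a hyperplane precisely when $s<n-1/2$.

**Keywords:** harmonic measure, dimension drop, Ahlfors regular sets, meso scale approximations

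## 1. Introduction

The harmonic measure of a fractal is often carried by a subset of smaller dimension. This *dimension drop* was established for various self-similar and conformal Cantor sets in [6], [18], [2], [17]. Azzam [1] proved it for all Ahlfors $s$-regular boundaries in $\mathbb R^{n+1}$ with $s>n$. He also proved it for uniformly non-flat boundaries when $s$ is close to $n$ in terms of their constants (see also [5], [12]). Regular sets with $s\le n-1$ are polar, and the question for $n-1<s<n$ was raised in [1]; see also [19, Conjecture 1.9]. Tolsa [16] obtained the drop for subsets of a hyperplane with $n-1/2\le s<n$.

The first regular sets without dimension drop are due to David, Jeznach and Julia [7], for small $s-(n-1)$. For $n\ge2$ their examples are products with a sphere, and they left the construction of Cantor sets open. Recently Cai, Jeznach and Tolsa [3] constructed planar $s$-regular sets with harmonic measure comparable to $\mathcal H^s$ for all $0<s<1$. In [4] they treat flat boundaries and obtain, in particular, examples on the line for all $0<s<1/2$.

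In the present paper the question is settled in every dimension, with equality in place of comparability. Let $\omega_E$ be the harmonic measure of $E$ with pole at infinity, normalized to have mass one. For all $n\ge1$ and $n-1<s<n$ we prove the following.

- There is an $s$-regular Cantor set $E\subset\mathbb R^{n+1}$ with
$$\omega_E=\frac{\mathcal H^s|_E}{\mathcal H^s(E)}.\tag{1}$$
It is generated by finitely many $C^{1,\alpha}$ maps whose differentials on $E$ are one and the same homothety (Theorem 2 in Section 7).
- Every $s$-regular probability measure on a uniformly disconnected compact metric space is carried to $\omega_E$ by a bi-Lipschitz map onto some $E\subset\mathbb R^{n+1}$ (Theorem 1 in Section 6). For $n=1$ the disconnectedness assumption is automatic.
- In both statements $E$ can be taken in a hyperplane if $s<n-1/2$.

No priority is claimed for the mere comparability of the two measures in the plane or on flat sets. To our knowledge, the range $n\ge2$, $n-1/2\le s<n$, where flat examples cannot exist, was open even for comparability, while the identity (1) and the embedding theorem are new in all dimensions.

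The starting point is the method of Maz'ya and Movchan [10]. They approximate the field of many small bodies $F_j$, placed at points $O_j$ without any periodicity, by a combination of capacitary potentials whose coefficients solve an algebraic system. For bodies in $\mathbb R^3$ held at a common potential, and in terms of the charges $Q_j$, their system reads
$$\frac{Q_i}{\operatorname{cap}(F_i)}+\sum_{j\ne i}\frac{Q_j}{|O_i-O_j|}=\text{const}.\tag{2}$$
We prescribe the charges in every generation of a Cantor construction and solve (2) for the bodies. In the meso scale regime the diagonal term can absorb the quadrature error of the sum, so no symmetric configuration of points is needed.

The idea of correcting the potential, generation by generation, through the sizes of the clusters comes from [7], and circular clusters appear in [7] and [3]. Sizes do not compensate for the variation of the neighbours' field across a cluster. We cancel this variation to high order by sliding the subclusters along a sphere or a disc, as charges move in a Faraday cage.

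Section 2 fixes the notation and Section 3 treats two model problems. The algebraic system is derived in Section 4 and solved in Section 5.

## 2. Notation and formulation of the problem

A probability measure $\mu$ on a compact metric space $(X,\varrho)$ of positive diameter is *$s$-regular* if the closed balls satisfy
$$C_0^{-1}\rho^s\le\mu(B(x,\rho))\le C_0\rho^s,\qquad x\in X,\quad 0<\rho\le\operatorname{diam}X.\tag{3}$$
Then $X$ is also called $s$-regular, and $\mu$ is comparable to $\mathcal H^s$.

The space is *uniformly disconnected* if $\varrho$ is comparable to an ultrametric (see [8]). For $s<1$ this follows from (3). Indeed, let a finite chain join $x$ to $y$ with steps at most $\epsilon R$, where $R=\varrho(x,y)$ and $\epsilon\le1$. Then $B(x,3R)$ contains at least $1/(3\epsilon)$ disjoint balls of radius $\epsilon R/2$, so (3) bounds $\epsilon$ from below. The infimum over chains of the largest step is therefore an ultrametric comparable to $\varrho$.

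Put $m=n-1$ and $k(\rho)=\int_\rho^1\tau^{-n}d\tau$, and write $k(x)=k(|x|)$ for $x\in\mathbb R^{n+1}$. This is the logarithmic kernel for $n=1$ and an affine function of the Newtonian kernel for $n\ge2$. For $b>0$,
$$k(bx)=k(b)+b^{-m}k(x),\qquad b^{-m}=1+mk(b).\tag{4}$$
The potential of a measure $\sigma$ is $U^\sigma=k*\sigma$.

We use two classical facts (see [9]).

- A nonzero compactly supported signed measure of total mass zero, whose variation has finite energy, has positive energy. Consequently, a probability measure on a compact set $E$ whose potential is a finite constant on $E$ is the equilibrium measure of $E$.
- The equilibrium measure is the limit $\omega_E$, as $x\to\infty$, of the normalized harmonic measures $\omega^x|_E/\omega^x(E)$. By Harnack's inequality it is comparable to $\omega^x|_E$ for each $x$ in the unbounded component of $\mathbb R^{n+1}\setminus E$.

Our problem is thus to position a given measure so that its potential is constant on its support.

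Two cases are treated together.

- **(S)** $K$ is the unit sphere, $\nu$ is its normalized surface measure, and $t=n$.
- **(D)** $K$ is the closed unit disc in the hyperplane $\Pi=\{x_{n+1}=0\}$, $\nu$ is the orthogonal projection to $\Pi$ of the normalized surface measure, and $t=n-1/2$.

In case (D) the density of $\nu$ is a multiple of $(1-|x|^2)^{-1/2}$. In both cases
$$\nu(B(x,\rho))\le C\rho^t\qquad\text{for all }x\text{ and }\rho.\tag{5}$$

Fix $s\in(m,t)$ and an integer $L>(1/s-1/t)^{-1}$. Let $\mathcal P$ be the space of polynomials on $\mathbb R^{n+1}$ of degree at most $L$, with some norm $\|\cdot\|$. We write $\langle\phi\rangle=\int\phi\,d\nu$, and $Jf\in\mathcal P$ is the Taylor polynomial of $f$ at the origin.

The large parameter is an integer $N$. Let $\ell$ be the largest power of $2$ not exceeding $c_0N^{-1/t}$, where $c_0=c_0(n)$ is fixed in Lemma 2. Put
$$r=N^{-1/s},\qquad \eta=r/\ell,\qquad \theta=N^{-1}r^{-m},\qquad \Lambda=\log N.\tag{6}$$
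Here $r$ will be the relative size of the bodies and $\ell$ their minimal spacing. Since $m<s<t\le n$, each of $\eta$, $\theta$ and $Nr^n$ is bounded by a negative power of $N$. For large $N$,
$$\eta^L\le N^{-1}\le\theta,\qquad Nr^n\le\tfrac14,\qquad \ell^{t-m}\le CN^{-1}\ell^{-m}=C\eta^m\theta.\tag{7}$$

Constants $c,C$ may depend on $n,s,L$, but not on $N$. Constants $C_N$ may depend on $N$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in all other variables. We always assume that $N$ is sufficiently large.

## 3. Model problems

### 3.1. A conductor in a polynomial field

The first lemma describes how the equilibrium charge of $K$ moves in a weak external field. It combines the classical polynomial property of potentials of ellipsoids with Moser's flow [11].

**Lemma 1.** *The potential $U^\nu$ equals a constant $V$ on $K$, and $\kappa:=1+mV>0$. There are $\delta>0$ and a smooth map $(\phi,x)\mapsto F_\phi(x)\in\mathbb R^{n+1}$, defined for $\phi\in\mathcal P$, $\|\phi\|\le\delta$, $|x|\le2$, such that*
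$$F_0(x)=x,\qquad |F_\phi(x)|\le3,\qquad |F_\phi(x)-F_\phi(y)|\ge|x-y|/2,$$
*and*
$$\int k\big(F_\phi(x)-F_\phi(y)\big)\,d\nu(y)+\phi(F_\phi(x))=V+\langle\phi\rangle,\qquad x\in K.\tag{8}$$
*In case (D), $F_\phi$ maps points of $\Pi$ to $\Pi$.*

*Proof.* We first check that, for a polynomial $q$, the potential $U^{q\nu}$ agrees on $K$ with a polynomial of degree at most $\deg q$. This potential is continuous by (5).

In case (S), the potential of a spherical harmonic is a multiple of the same harmonic on $K$. In case (D) with $n=1$, the Chebyshev polynomials satisfy $U^{T_j\nu}=T_j/j$ on $K$ for $j\ge1$, and $U^\nu=\log2$ there.

In case (D) with $n\ge2$, polar coordinates about an interior point $x$ of the disc give
$$\int_K\frac{q(y)\,dy}{|x-y|^{n-1}\sqrt{1-|y|^2}}=\frac12\int_{S^{n-1}}\int_0^\pi q\Big(x^\perp+\sqrt{1-|x^\perp|^2}\,\cos\vartheta\;e\Big)\,d\vartheta\,de,$$
where $x^\perp=x-(x\cdot e)e$. Odd powers of $\cos\vartheta$ integrate to zero, so the right-hand side is a polynomial of degree at most $\deg q$.

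In particular, $U^\nu=V$ on $K$, and $\kappa=\int|x-y|^{-m}d\nu(y)>0$ for $x\in K$.

Let $\mathcal Q$ consist of the restrictions to $K$ of those $q\in\mathcal P$ with $\langle q\rangle=0$. The operator $q\mapsto U^{q\nu}|_K$ maps $\mathcal Q$ into itself, because $\langle U^{q\nu}\rangle=V\langle q\rangle$. It is injective by positivity of the energy, and hence bijective. We may therefore choose $q\in\mathcal P$, linear in $\phi$, with $\langle q\rangle=0$ and
$$U^{(1+q)\nu}+\phi=V+\langle\phi\rangle\quad\text{on }K.\tag{9}$$
In case (D) we take $q$ independent of $x_{n+1}$. In both cases $q$ has zero mean on the unit sphere.

On the sphere the Laplace–Beltrami operator is $\Delta_S=\Delta-(x\cdot\nabla)^2-(n-1)\,x\cdot\nabla$. This expression does not raise the degree of a polynomial and preserves independence of $x_{n+1}$. Hence there is a polynomial $\psi$ of the same type as $q$, linear in $\phi$, with $-\Delta_S\psi=q$ on the sphere.

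Put $Y=\nabla\psi-(x\cdot\nabla\psi)x$. Integration by parts on the sphere gives
$$\int Y\cdot\nabla g\,d\nu=\int qg\,d\nu$$
for smooth $g$. In case (D), one applies the spherical identity to $g(x_1,\dots,x_n,0)$.

Let $F_\phi$ be the time-one map of $dx/d\tau=Y(x)/(1+\tau q(x))$. For small $\delta$ it is smooth in $(\phi,x)$ and $C^1$-close to the identity on $\{|x|\le2\}$. The field $Y$ is tangent to the unit sphere and, in case (D), to $\Pi$. Thus the flow preserves $K$, and also $\Pi$ in case (D).

If $g_\tau$ is constant along the flow, then
$$\frac d{d\tau}\int g_\tau(1+\tau q)\,d\nu=\int(qg_\tau-Y\cdot\nabla g_\tau)\,d\nu=0.$$
So $F_\phi$ carries $\nu$ to $(1+q)\nu$, and (8) is (9) evaluated at $F_\phi(x)$. $\square$

### 3.2. Replacement of the conductor by point charges

Let $\gamma_1,\dots,\gamma_M$ satisfy
$$\sum_j\gamma_j=1,\qquad |N\gamma_j-1|\le3N^{-1/3}.\tag{10}$$
Put $V_N=V$ if $n\ge2$, and $V_N=V-\Lambda/N$ if $n=1$. For points $p_1,\dots,p_M$, the error in the discrete version of (8) is
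$$D_i(\phi)=\sum_{j\ne i}\gamma_j\,k\big(F_\phi(p_i)-F_\phi(p_j)\big)+\phi(F_\phi(p_i))-\langle\phi\rangle-V_N.\tag{11}$$

**Lemma 2.** *If $c_0$ is small enough, there are points $p_j$ within distance $C\ell$ of $K$, lying in $\Pi$ in case (D), such that*
$$|p_i-p_j|\ge\ell\quad(i\ne j),\qquad \sum_{j\ne i}|p_i-p_j|^{-n}\le C\Lambda\ell^{-n},\tag{12}$$
$$|D_i(0)|+\sup_{\|\phi\|\le\delta}|\nabla_\phi D_i(\phi)|\le C\Lambda^2\eta^m\theta.\tag{13}$$
*For $n=1$ there is, in addition, an absolute constant $A$ with*
$$|D_i(0)|\le A/N=A\theta.\tag{14}$$

*Proof. Step 1: choice of the points.* Dyadic cubes are taken half-open, of the form $a+[0,\lambda)^{n+1}$. We choose $\ell$-separated points for which $\sigma=\sum_j\gamma_j\delta_{p_j}-\nu$ satisfies
$$|\sigma(Q)|\le C/N\quad\text{for every dyadic cube }Q\text{ of side between }\ell\text{ and }1.\tag{15}$$

Let $n\ge2$. By (5), for small $c_0$ every cube of side $\ell$ has $\nu$-measure at most $1/(2N)$. Order the dyadic cubes of side $\ell$ and positive measure so that those contained in any dyadic cube of side at most $1$ are consecutive. Assign to them consecutive half-open intervals $I_Q$ of lengths $\nu(Q)$ which tile $(0,1]$.

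Let $p_j$ be the vertex $a$ of the cube $Q$ for which $\gamma_1+\dots+\gamma_j\in I_Q$. Since $\gamma_j>1/(2N)$, these are distinct points of $\ell\mathbb Z^{n+1}$. In case (D) they lie in $\Pi$. Each cube in (15) corresponds to a subinterval of $(0,1]$, which proves (15).

Let $n=1$, and identify $\mathbb R^2$ with $\mathbb C$. In case (S), divide the circle into consecutive arcs of measures $\gamma_j$, and let $p_j$ be their midpoints. In case (D), put $p_j=\cos\vartheta_j$, where $0=\vartheta_1<\dots<\vartheta_M=\pi$ and the gaps $\vartheta_{j+1}-\vartheta_j$ are proportional to $\gamma_j+\gamma_{j+1}$. (For equal weights these are the Chebyshev–Lobatto points, for which (14) is classical [13].)

The separation is at least $c/N$ and $c/N^2$ respectively, hence at least $\ell$. Moreover $\sigma$ is $O(1/N)$ on every arc, respectively interval. A square meets $K$ in a bounded number of these, so (15) holds.

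In all cases a ball of radius $\rho\ge\ell$ contains at most $C(\rho/\ell)^n$ of the points, because they are $\ell$-separated and lie within $C\ell$ of $K$. Summation over dyadic $\rho$ proves (12).

*Step 2: a quadrature estimate.* Let $g(x,y)$ be defined for $x\ne y$ in $B(0,2)$, and assume
$$|g|\le C|x-y|^{-m},\qquad |\nabla_{x,y}g|\le C|x-y|^{-n},\qquad \int g(x,y)\,d\nu(y)=0\quad(x\in K).\tag{16}$$
We claim that
$$\Big|\sum_{j\ne i}\gamma_j\,g(p_i,p_j)\Big|\le C\Lambda^2N^{-1}\ell^{-m}.\tag{17}$$

Put $u(y)=g(p_i,y)\chi(|y-p_i|/\ell)$, where $\chi$ is smooth, vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. The sum in (17) equals $\int u\,d\nu+\int u\,d\sigma$.

Take $x\in K$ with $|x-p_i|\le C\ell$, and compare $u$ with $g(x,\cdot)$. For a large constant $C'$, (5) and (16) give
$$\Big|\int u\,d\nu\Big|\le C\int_{|y-x|\le C'\ell}\big(|y-x|^{-m}+|y-p_i|^{-m}\big)d\nu+C\ell\int_{|y-x|>C'\ell}\frac{d\nu}{|y-x|^{n}}\le C\Lambda\ell^{t-m}.$$
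By (7), this is within the bound (17).

Let $\mathcal D_\lambda$ be the family of dyadic cubes of side $\lambda$ which meet $K\cup\{p_1,\dots,p_M\}$. Fix a dyadic $\lambda_0=\lambda_0(n)\le1$ such that these cubes lie in $B(0,2)$ for $\lambda\le\lambda_0$. If $\ell\le\lambda\le\rho$, at most $C(\rho/\lambda)^n$ of them meet $B(p_i,\rho)$. We use $|u|\le C\ell^{-m}$ on the cubes within distance $\lambda$ of $p_i$, and $|\nabla u|\le C|y-p_i|^{-n}$ on the others. This gives
$$\sum_{Q\in\mathcal D_\lambda}\operatorname{osc}_Qu\le C\ell^{-m}+C\Lambda\lambda^{1-n}\le C\Lambda\ell^{-m},\qquad \ell\le\lambda\le\lambda_0.$$

Let $u_\lambda$ be equal, on each $Q\in\mathcal D_\lambda$, to the value of $u$ at the centre of $Q$. On the support of $\sigma$,
$$u=u_{\lambda_0}+\sum_{\ell<\lambda\le\lambda_0}(u_{\lambda/2}-u_\lambda)+(u-u_\ell),$$
where $\lambda$ runs over dyadic numbers. Each of these $O(\Lambda)$ terms has $\sigma$-integral at most $C\Lambda\ell^{-m}/N$ in modulus. For all terms but the last this follows from (15). For the last it follows because the total variation of $\sigma$ on a cube of side $\ell$ is at most $C/N$. This proves (17).

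*Step 3: proof of (13).* For $n\ge2$ the kernel $g=k(x-y)-V$ satisfies (16), and $D_i(0)$ differs from the sum in (17) by $O(1/N)$. For $n=1$ the bound on $D_i(0)$ will follow from (14).

For any $n$, let $\partial$ denote differentiation in $\phi$ in a unit direction, and take
$$g(x,y)=\nabla k\big(F_\phi(x)-F_\phi(y)\big)\cdot\big(\partial F_\phi(x)-\partial F_\phi(y)\big)+\partial\big[\phi(F_\phi(x))-\langle\phi\rangle\big].$$
The two bounds in (16) follow from Lemma 1. The integral vanishes by differentiation of (8). Since $\partial D_i$ differs from the sum in (17) by $O(1/N)$, we obtain (13).

*Step 4: proof of (14).* Let the unit circle be tiled by arcs of normalized lengths $\lambda_j$ comparable to $1/N$, with midpoints $\zeta_j$. Then
$$\sum_{j\ne i}\lambda_j\,k(\zeta_i-\zeta_j)=-\lambda_i\Lambda+O(1/N).\tag{18}$$
Indeed, $k(\zeta_i-\cdot)$ has mean zero on the circle, and the $i$-th arc contributes $\lambda_i\Lambda+O(1/N)$ to this mean. On the $j$-th arc the midpoint rule has error at most $CN^{-3}|\zeta_i-\zeta_j|^{-2}$, and these errors sum to $O(1/N)$. By (10), $\gamma_i\Lambda=\Lambda/N+O(1/N)$. This settles case (S), where $V=0$.

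In case (D) we have $V=\log2$. With $\zeta_j=\exp(\sqrt{-1}\,\vartheta_j)$,
$$k(p_i-p_j)=\log2+k(\zeta_i-\zeta_j)+k(\zeta_i-\bar\zeta_j).$$
The $2M-2$ distinct points $\zeta_j,\bar\zeta_j$ are the midpoints of arcs which tile the circle and have lengths proportional to $\gamma_j$. Give these points the weights $\gamma_j$, and let $\Sigma_i$ be the potential at $\zeta_i$ of all the other points. By (18), $\Sigma_i=-\gamma_i\Lambda+O(1/N)$. For $1<i<M$,
$$\sum_{j\ne i}\gamma_jk(p_i-p_j)=(1-\gamma_i)\log2+\Sigma_i+\big[\gamma_1k(\zeta_i-1)+\gamma_Mk(\zeta_i+1)-\gamma_ik(\zeta_i-\bar\zeta_i)\big].$$
Since $|\zeta_i-\bar\zeta_i|=|\zeta_i-1||\zeta_i+1|$, the bracket is $O(N^{-4/3}\Lambda)$ by (10). For $i=1$ or $i=M$, the bracket is replaced by $\gamma_Mk(2)$ or $\gamma_1k(2)$. This proves (14). $\square$

## 4. The meso scale algorithm

Consider a tree of finite words in which each word $w$ has finitely many children $w1,w2,\dots$. The length of $w$ is $|w|$, and $w|g$ is its initial segment of length $g$. The tree is *admissible* if it carries charges $\mu_w$ such that
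$$\mu_\emptyset=1,\qquad\sum_j\mu_{wj}=\mu_w,\qquad |a_w-1|\le N^{-1/3},\quad\text{where }a_w=N^{|w|}\mu_w.\tag{19}$$
For each $w$ the weights $\gamma_{wj}=\mu_{wj}/\mu_w$ satisfy (10). Let $p_{wj}$ and $D_{wj}$ be the corresponding points and functions of Lemma 2.

Put $\beta_*=A+1$ if $n=1$, and $\beta_*=1/(2m)$ if $n\ge2$. To each word we attach an unknown
$$\xi_w=(\beta_w,\phi_w)\in\mathbb R\times\mathcal P,\qquad|\beta_w|\le\beta_*,\quad\|\phi_w\|\le\delta.$$
Let $\Xi$ be the set of all such families $\xi=(\xi_w)$.

The size $b_w$ of a cluster is defined by $k(b_w)=\beta_w$. It is a smooth function of $\beta_w$, with values in an interval $[1/b_*,b_*]$ independent of $N$. The centres of the clusters are defined by $x_\emptyset=0$ and
$$P_{wj}=F_{\phi_w}(p_{wj}),\qquad z_{wj}=b_wP_{wj},\qquad x_{wj}=x_w+r^{|w|}z_{wj}.\tag{20}$$
In case (D) they all lie in $\Pi$.

Let $v\ne w$ have the same length $h$. Let $u$ be their longest common initial segment, so that $w$ begins with $ui$ and $v$ with $uj$, where $i\neq j$. We write
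$$d=d(w,v)=h-|u|,\qquad y_{wv}=r^{-h}(x_w-x_v),\qquad\rho_{wv}=r^{-d}|p_{ui}-p_{uj}|.$$
By (12), $\rho_{wv}\ge\ell r^{-d}\ge1/\eta$. Sums over $v\ne w$ always run over words of length $|w|$.

**Lemma 3.** *For every $\xi\in\Xi$,*
$$c\rho_{wv}\le|y_{wv}|\le Cr^{-d},\qquad\sum_{v:\,d(w,v)=d}\rho_{wv}^{-n}\le C\Lambda\eta^n4^{-d}.\tag{21}$$

*Proof.* By (20),
$$y_{wv}=r^{-d}(z_{ui}-z_{uj})+\sum_{g=|u|+2}^{h}r^{g-1-h}(z_{w|g}-z_{v|g}).\tag{22}$$
The modulus of the first term lies between $\rho_{wv}/(2b_*)$ and $6b_*r^{-d}$. The sum is $O(r^{1-d})=O(\eta\rho_{wv})$. This gives the first assertion.

By (19), each word $uj$ has at most $2N^{d-1}$ descendants of length $h$. Hence, by (12), the sum in (21) is at most
$$CN^{d-1}r^{dn}\Lambda\ell^{-n}=C\Lambda\eta^n(Nr^n)^{d-1}.$$
It remains to use (7). $\square$

For $|w|=h$, the counterpart of the left-hand side of (2) is
$$\Gamma_w=\mu_w\,k(r^h)+\sum_{v\ne w}\mu_v\,k(x_w-x_v).\tag{23}$$
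Our aim is to make $\Gamma_w$ independent of $w$ up to $O(\theta^h)$.

The rescaled field acting on the cluster $w$ from the children of the other clusters is
$$f_w(z)=\sum_{v\ne w}\sum_j\frac{\mu_{vj}}{\mu_w}\,G(z;y_{wv},z_{vj},b_w),\qquad |z|\le3,\tag{24}$$
where
$$G(z;y,\zeta,b)=b^m\big[k(y+bz-\zeta)-k(y)\big].$$
In particular $f_\emptyset=0$. Consecutive generations are related by the exact identity
$$\frac{\Gamma_{wi}-\Gamma_w}{\theta^{h}}=a_wb_w^{-m}\Big\{\sum_{j\ne i}\gamma_{wj}k(P_{wi}-P_{wj})+f_w(P_{wi})\Big\}+a_w\beta_w+a_{wi}\frac{k(r)-\beta_w}N.\tag{25}$$

To verify it, note that by (4) the words $v\ne w$ and their children contribute $r^{-hm}\mu_wb_w^{-m}f_w(P_{wi})$ to $\Gamma_{wi}-\Gamma_w$. For the remaining terms, (4) gives
$$k(x_{wi}-x_{wj})=k(r^h)+r^{-hm}\big(\beta_w+b_w^{-m}k(P_{wi}-P_{wj})\big),$$
$$k(r^{h+1})=k(r^h)+r^{-hm}k(r).$$
The multiples of $k(r^h)$ cancel because $\sum_j\mu_{wj}=\mu_w$. Finally, $r^{-hm}\mu_w=\theta^ha_w$ and $r^{-hm}\mu_{wi}=\theta^ha_{wi}/N$.

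Comparison of (25) with (11) shows how to choose the unknowns. The choice $\phi_w=Jf_w$ makes the braces almost independent of $i$. The size parameter $\beta_w$ then removes the error inherited from the previous generation.

## 5. The nonlinear algebraic system

We first estimate the fields $f_w$. Put $G^\circ=G-JG$, where $J$ acts in $z$. Let $|z|\le3$, $|\zeta|\le3b_*$, $1/b_*\le b\le b_*$ and $|y|\ge12b_*$. Since $|\nabla^jk(y)|\le C_j|y|^{-m-j}$ for $j\ge1$, Taylor's formula gives
$$\begin{aligned}\|JG\|+|y|\,\|\nabla_yJG\|+\|\nabla_{\zeta,b}JG\|&\le C|y|^{-n},\\ |G^\circ|+|y|\,|\nabla_yG^\circ|+|\nabla_{z,\zeta,b}G^\circ|&\le C|y|^{-n-L}.\end{aligned}\tag{26}$$
Set $R_w=f_w-Jf_w$. We have $\sum_j\mu_{vj}/\mu_w\le2$ and $\rho_{wv}^{-L}\le\eta^L\le\theta$. Hence Lemma 3 yields
$$\|Jf_w\|\le C\Lambda\eta^n,\qquad\|R_w\|_{C^1(B(0,3))}\le C\Lambda\eta^n\theta.\tag{27}$$

In particular $\|Jf_w\|\le\delta$. For every $\xi\in\Xi$ we may therefore define $e_\emptyset=0$ and
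$$\theta e_{wi}=a_wb_w^{-m}\big[D_{wi}(Jf_w)+R_w(P_{wi})\big]+(a_{wi}-1)\frac{k(r)-\beta_w}N,\tag{28}$$
$$Z_w=a_wb_w^{-m}\big(V_N+\langle Jf_w\rangle\big)+a_w\beta_w+\frac{k(r)-\beta_w}N-V-\kappa\beta_w.\tag{29}$$
The system to be solved is
$$\phi_w=Jf_w,\qquad\beta_w=-\kappa^{-1}(e_w+Z_w)\qquad\text{for all words }w.\tag{30}$$
We write it as $\xi=\mathcal T\xi$.

**Lemma 4.** *For large $N$ and any admissible tree, $\mathcal T$ maps $\Xi$ into itself and is continuous in the product topology. The system (30) has a solution in $\Xi$, and every such solution satisfies*
$$\Big|\Gamma_w-\frac V{1-\theta}\Big|\le C\theta^{|w|}.\tag{31}$$

*Proof.* By (13) and (27),
$$|D_{wi}(Jf_w)-D_{wi}(0)|+|R_w(P_{wi})|\le C\Lambda^3\eta^n\theta=o(1)\,\theta.$$
We estimate $D_{wi}(0)$ by (14) if $n=1$ and by (13) if $n\ge2$. This gives
$$\theta^{-1}\big|D_{wi}(Jf_w)+R_w(P_{wi})\big|\le\begin{cases}A+o(1),&n=1,\\ o(1),&n\ge2.\end{cases}\tag{32}$$
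Next, $|k(r)-\beta_w|/N\le C\Lambda\theta$. By (19), the last term in (28) is therefore $o(1)\theta$. Since $a_w=1+o(1)$, and $b_w^{-m}=1$ when $n=1$, the numbers $|e_w|$ also obey the bound on the right of (32).

By (4), $b_w^{-m}V+\beta_w=V+\kappa\beta_w$. The quantities $a_w-1$, $V_N-V$, $\langle Jf_w\rangle$ and $\Lambda\theta$ are all $o(1)$, so $Z_w=o(1)$. As $\kappa=1$ for $n=1$, in both cases $\kappa^{-1}|e_w+Z_w|\le\beta_*$ for large $N$. Together with (27), this shows that $\mathcal T\Xi\subset\Xi$.

Each component of $\mathcal T\xi$ is a continuous function of finitely many components of $\xi$. The set $\Xi$ is convex and compact in the product topology. The Schauder–Tychonoff theorem provides a fixed point.

At a fixed point, (11) shows that the braces in (25) equal
$$V_N+\langle Jf_w\rangle+D_{wi}(Jf_w)+R_w(P_{wi}).$$
By (28)–(30), the identity (25) becomes
$$\theta^{-h}(\Gamma_{wi}-\Gamma_w)=V+\kappa\beta_w+Z_w+\theta e_{wi}=V-e_w+\theta e_{wi}.$$
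Since $\Gamma_\emptyset=e_\emptyset=0$, induction gives
$$\Gamma_w=V(1+\theta+\dots+\theta^{h-1})+\theta^he_w,\qquad |w|=h.$$
This proves (31). $\square$

## 6. Embeddings with prescribed harmonic measure

Along every infinite branch of an admissible tree the points $x_w$ converge. Let $E$ be the set of these limits, and let $E_w$ be the part coming from branches through $w$. Then $E_w\subset B(x_w,Cr^{|w|})$.

If $x,y\in E$ come from branches whose longest common initial segment is $u$, then (21) gives
$$c\ell r^{|u|}\le|x-y|\le Cr^{|u|}.\tag{33}$$
Thus $E$ is a Cantor set, and there is a unique probability measure $\mu$ on $E$ with $\mu(E_w)=\mu_w$ for all $w$.

**Lemma 5.** *The measure $\mu$ is $s$-regular. If $\xi$ solves (30), then $\mu=\omega_E$.*

*Proof.* Regularity, with constants depending on $N$, follows from (33), because $\mu_w$ is comparable to $r^{s|w|}$.

Let $x\in E_w$ and $|w|=h$. By (4) and (23),
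$$U^\mu(x)-\Gamma_w=r^{-hm}\int_{E_w}k\Big(\frac{x-y}{r^h}\Big)d\mu(y)+\sum_{v\ne w}\int_{E_v}\big[k(x-y)-k(x_w-x_v)\big]d\mu(y).$$
Since $\mu$ is $s$-regular and $s>m$, the first term is at most $C_Nr^{h(s-m)}=C_N\theta^h$ in modulus. The integrand over $E_v$ is at most $Cr^{-hm}\rho_{wv}^{-n}$ in modulus, so the second term is $O(\theta^h)$ by (21).

Letting $h\to\infty$ and using (31), we find $U^\mu(x)=V/(1-\theta)$ at every point of $E$. Hence $\mu$ is the equilibrium measure. $\square$

We can now prove the first of the two main results.

**Theorem 1.** *Let $n\ge1$ and $n-1<s<n$. Let $\mu_X$ be an $s$-regular probability measure on a compact metric space $X$. If $n\ge2$, assume that $X$ is uniformly disconnected. Then there is a bi-Lipschitz embedding $\Phi:X\to\mathbb R^{n+1}$ such that*
$$\omega_{\Phi(X)}(\Phi(B))=\mu_X(B)\qquad\text{for all Borel sets }B\subset X.$$
*If $s<n-1/2$, then $\Phi(X)$ can be taken in a hyperplane.*

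*Proof.* We use case (S), or case (D) for the last assertion. By Section 2 we may assume that $\varrho$ is an ultrametric and that $\operatorname{diam}X=1$. The closed balls of any given radius then form a finite partition of $X$. In this proof $N$ is also large in terms of the constant $C_0$ in (3).

Let $h\ge1$, and let $Y$ be a ball of radius $r^{h-1/2}$. The integer $M_Y=\lfloor N^h\mu_X(Y)\rfloor$ is comparable to $N^{1/2}$. The ball $Y$ is a disjoint union of balls of radius $r^{h+1/2}$, each of mass at most $C_0N^{-h-1/2}$.

List these smaller balls, and cut the list whenever the accumulated mass first reaches a multiple of $\mu_X(Y)/M_Y$. This divides $Y$ into $M_Y$ groups, each of mass
$$\mu_X(Y)/M_Y+O(N^{-h-1/2})=N^{-h}\big(1+O(N^{-1/2})\big).$$
The groups obtained from all such $Y$ form the partition of generation $h$. Generation $0$ consists of $X$ alone.

A group of generation $h+1$ lies in one ball of radius $r^{h+1/2}$, and hence in one group of generation $h$. The groups can therefore be labelled $X_w$ by the words of a tree. With $\mu_w=\mu_X(X_w)$, this tree is admissible for large $N$. Its infinite branches correspond bijectively to the points of $X$, since the groups are compact and their diameters tend to zero.

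If $h$ is the last generation in which two points belong to the same group, their distance lies between $r^{h+3/2}$ and $r^{h-1/2}$.

Solve (30) by Lemma 4, and let $\Phi$ send each point of $X$ to the limit of $x_w$ along its branch. By (33), $\Phi$ is bi-Lipschitz. It carries $\mu_X$ to $\mu$, which equals $\omega_E$ by Lemma 5. $\square$

## 7. Equality of harmonic and Hausdorff measures

A bi-Lipschitz map distorts $\mathcal H^s$, so Theorem 1 gives only comparability of $\omega_E$ and $\mathcal H^s|_E$. To obtain equality we show that the shape of a cluster can be made almost independent of its remote ancestors. The connection between this property and $C^{1,\alpha}$ smoothness is familiar from Sullivan's work on scaling functions [15].

**Theorem 2.** *For every $n\ge1$ and $n-1<s<n$ there is an $s$-regular Cantor set $E\subset\mathbb R^{n+1}$ such that*
$$\omega_E=\mathcal H^s|_E\big/\mathcal H^s(E).$$
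*Moreover, for some $N$ and some $\alpha\in(0,1)$, the set $E$ is the disjoint union of $S_1(E),\dots,S_N(E)$, where each $S_\iota$ is a $C^{1,\alpha}$ map of $\mathbb R^{n+1}$ whose differential equals $N^{-1/s}I$ at every point of $E$. If $s<n-1/2$, then $E$ can be taken in a hyperplane.*

The proof requires one more lemma. Take the tree of all words in the letters $1,\dots,N$, with $\mu_w=N^{-|w|}$. Then $a_w=1$, and we use the same points $p_j$ and functions $D_j$ at every word.

Write $|(\beta,\phi)|=|\beta|+\|\phi\|$. Let $\Xi_0$ consist of those $\xi\in\Xi$ for which
$$|\xi_{\iota w}-\xi_w|\le2(\beta_*+\delta)\,2^{-|w|}\qquad\text{for all letters }\iota\text{ and all words }w.\tag{34}$$

**Lemma 6.** *For large $N$ the system (30) has a solution in $\Xi_0$. For every $\xi\in\Xi_0$ and all $v\ne w$ of equal length, with longest common initial segment $u$,*
$$|y_{\iota w,\iota v}-y_{wv}|\le C2^{-|u|}\rho_{wv}.\tag{35}$$

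*Proof.* Fix $\xi\in\Xi_0$ and a letter $\iota$. A prime will indicate that $\iota$ has been prefixed to all words. Thus $b_w'=b_{\iota w}$, $y'_{wv}=y_{\iota w,\iota v}$, and so on. Note that $\rho'_{wv}=\rho_{wv}$.

The maps $F_\phi(x)$ and $bF_\phi(x)$ are smooth in $(\beta,\phi,x)$. Hence (34) implies
$$|b'_w-b_w|+|P'_{wj}-P_{wj}|+|z'_{wj}-z_{wj}|\le C2^{-|w|},\tag{36}$$
$$|(z'_{ui}-z'_{uj})-(z_{ui}-z_{uj})|\le C2^{-|u|}|p_i-p_j|.$$
Under priming, the first term of (22) therefore changes by at most $C2^{-|u|}\rho_{wv}$. The sum in (22) changes by at most $C2^{-|u|}r^{1-d}\le C2^{-|u|}\rho_{wv}$. This proves (35).

Let $|w|=h$. We compare the terms of $f_w$ indexed by $v$ with the terms of $f'_w$ indexed by $\iota v$. Their weights in (24) all equal $1/N$.

Both $y_{wv}$ and $y'_{wv}$ lie outside the ball of radius $c\rho_{wv}$ about the origin. They can be joined outside this ball by a path of length at most $C|y'_{wv}-y_{wv}|$. By (26), (35) and (36), with $d=d(w,v)$, the corresponding polynomials $JG$ differ by at most $C2^{d-h}\rho_{wv}^{-n}$. The corresponding remainders $G^\circ$ differ by at most $C\theta\,2^{d-h}\rho_{wv}^{-n}$. By (21),
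$$\sum_{v\ne w}2^{d(w,v)-h}\rho_{wv}^{-n}\le C\Lambda\eta^n2^{-h}.$$

The remaining terms of $f'_w$ come from words which do not begin with $\iota$. For these words $d=h+1$. By (21) and (26), they contribute at most $C\Lambda\eta^n4^{-h}$ to $Jf'_w$, and at most $C\theta\Lambda\eta^n4^{-h}$ to $R'_w$. Altogether,
$$\|Jf'_w-Jf_w\|+\theta^{-1}\sup_{|z|\le3}|R'_w-R_w|\le C\Lambda\eta^n2^{-h}.\tag{37}$$

For the present tree, (28) and (29) reduce to
$$e_{wi}=(1+m\beta_w)\cdot\theta^{-1}\big[D_i(Jf_w)+R_w(P_{wi})\big],$$
$$Z_w=(1+m\beta_w)\big(V_N-V+\langle Jf_w\rangle\big)+\big(k(r)-\beta_w\big)/N.$$
By (13), (27), (36) and (37), priming changes the second factor of $e_{wi}$ by at most $C\Lambda^3\eta^n2^{-h}$. If $n=1$, the first factor is constant. If $n\ge2$, the first factor changes by $O(2^{-h})$, while the second is $o(1)$ by (32). In both cases
$$|e'_{wi}-e_{wi}|\le o(1)\,2^{-h}.$$
Similarly, (27), (34) and (37) give $|Z'_w-Z_w|\le o(1)\,2^{-h}$.

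It follows that $|(\mathcal T\xi)_{\iota w}-(\mathcal T\xi)_w|\le o(1)\,2^{-|w|}$ for every nonempty word $w$. For the empty word, (34) holds throughout $\Xi$. Thus $\mathcal T\Xi_0\subset\Xi_0$ for large $N$. The set $\Xi_0$ is compact and convex and contains $0$, so the Schauder–Tychonoff theorem applies again. $\square$

*Proof of Theorem 2.* Use case (S), or case (D) for the last assertion, and take the solution given by Lemma 6. By Lemma 5, $E$ is $s$-regular and $\omega_E(E_w)=N^{-|w|}$.

Let $S_\iota:E\to E_\iota$ be the bijection which prefixes the letter $\iota$ to a branch. Multiplying (35) by $r^{|w|+1}$ and using (21), we obtain
$$|x_{\iota w}-x_{\iota v}-r(x_w-x_v)|\le Cr2^{-|u|}|x_w-x_v|.$$
Passing to the limit along two branches with longest common initial segment $u$ gives
$$|S_\iota(x)-S_\iota(y)-r(x-y)|\le Cr2^{-|u|}|x-y|.\tag{38}$$

On each $E_w$ with $|w|=h$, the map $S_\iota$ therefore multiplies all distances by $r(1+O(2^{-h}))$. Split a Borel set $B\subset E$ into the pieces $B\cap E_w$ and let $h\to\infty$. This shows that
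$$\mathcal H^s(S_\iota(B))=r^s\,\mathcal H^s(B)=N^{-1}\mathcal H^s(B).$$
By induction,
$$\mathcal H^s(E_w)=N^{-|w|}\mathcal H^s(E)=\omega_E(E_w)\,\mathcal H^s(E).$$
Regularity gives $0<\mathcal H^s(E)<\infty$, and a finite Borel measure on $E$ is determined by its values on the sets $E_w$. This proves the identity.

Finally, define $\alpha\in(0,1)$ by $r^\alpha=1/2$. By (33) and (38), the map $g(x)=S_\iota(x)-rx$ satisfies $|g(x)-g(y)|\le C_N|x-y|^{1+\alpha}$ on $E$. By Whitney's extension theorem [14, Chapter VI], such a map extends to a $C^{1,\alpha}$ map of $\mathbb R^{n+1}$ whose differential vanishes on $E$. $\square$

We conclude by showing that the ranges of $s$ are optimal. Write $\dim\omega$ for the infimum of the Hausdorff dimensions of Borel sets of full harmonic measure. We use two published theorems.

- If $\Omega\subset\mathbb R^{n+1}$ is a domain with $s$-regular boundary and $s>n$, then $\dim\omega<s$ (Azzam [1]).
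- If $E$ is a compact $s$-regular subset of a hyperplane and $n-1/2\le s<n$, then $\dim\omega<s$ for $\mathbb R^{n+1}\setminus E$ (Tolsa [16, Theorem 1.1]).

**Corollary.** *Let $n\ge1$ and $s>n-1$. A compact $s$-regular set $E\subset\mathbb R^{n+1}$ with $\omega_E$ comparable to $\mathcal H^s|_E$ exists if and only if $s\le n$. For $s<n$, such a set exists in a hyperplane if and only if $s<n-1/2$. Both statements remain true when comparability is replaced by the identity (1).*

*Proof.* Existence follows from Theorem 2 for $s<n$, and the sphere is an example for $s=n$.

Conversely, comparability implies $\dim\omega_E=s$ and $\operatorname{supp}\omega_E=E$. In particular, $E$ is the boundary of the unbounded component of its complement. Azzam's theorem then excludes $s>n$. Tolsa's theorem excludes subsets of a hyperplane with $n-1/2\le s<n$. $\square$
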